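\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[a4paper,hmargin=2.8cm,vmargin=3.3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}

\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\emptyset}{\varnothing}
\newcommand{\e}{\varepsilon}
\newcommand{\spt}{{\rm spt}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}

\begin{document}

\title{Atoms and spectra of stationary processes on $\bZ$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the atoms of the distribution of a totally ergodic non-constant
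stationary process on $\bZ$ have total mass at most the Lebesgue measure of its
spectrum. This is sharp for every compact set. We then use a general form of this
inequality to characterize the universal sampling sets in $\bZ$. We also show that
every subset of the circle of measure greater than $\frac12$ carries the spectral
measure of a mixing unimodular process.
\end{abstract}

\section{Introduction}

The covariances of a stationary process $\xi\colon\bZ\to\bC$ are the moments of its
{\em spectral measure} $\rho$ on the unit circle $\bT$. The closed support
$\spt(\rho)$ is {\em the spectrum} of $\xi$. Building on theorems of Szeg\H{o} and
Helson, Borichev, Sodin and Weiss~\cite{BSW} proved that a finitely valued process
whose spectrum misses an arc is periodic. The same holds for ergodic processes with
a uniformly discrete set of values~\cite{BNS,BSW}. They asked for further
restrictions that the values of a process place on its spectral measure.

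We will show that their theorem is the endpoint of an exact inequality. Let $m$ be
the normalized Lebesgue measure on $\bT$. {\em If $\xi$ is not constant and is totally
ergodic, that is, every non-zero power of the shift is ergodic, then}
\begin{equation}\label{eq:intro}
\sum_{x\in\bC}\bP\{\xi(0)=x\}\le m(\spt(\rho))\,.
\end{equation}
The bound is sharp for each compact set in the role of the spectrum. For an
arbitrary stationary process it remains true once we discard the arithmetic
progressions on which $\xi$ is constant (Theorem~\ref{thm:main}). In particular,
{\em a process with countably many values and a gap in the spectrum has periodic
realizations}, with no separation of the values required.

Keeping only the atom at the origin, we get
\[
\bP\{\xi(0)\ne0\}+m(\spt(\rho))\ge1\,.
\]
This is a counterpart on $\bZ$ of the inequality
$|{\rm supp}\,f|+|{\rm supp}\,\widehat f\,|\ge p+1$ for cyclic groups of prime order,
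which Tao~\cite{Tao} derived from Chebotarev's theorem. Total ergodicity plays the
part of primality. The classical theory of Fabry and P\'olya gives this inequality
only with the spectrum replaced by the shortest arc containing it. The later work
on~\cite{BSW} known to us goes in other directions: \cite{BKS} studies prediction
errors for measures with deep zeroes, and~\cite{LR} proves periodicity of
integer-valued fields on $\bZ^d$ with simply connected spectrum.

Our second result has no randomness in its statement. By Landau's
theorem~\cite{Landau}, if the exponentials $\{t^n\}_{n\in\Lambda}$ form a frame in
$L^2(K)$, then the lower uniform density of $\Lambda\subset\bZ$ is at least $m(K)$.
When $K$ is not an arc, density alone is far from sufficient. Olevskii and
Ulanovskii~\cite{OU} discovered that there are nevertheless {\em universal} sets,
which serve all compact $K$ of measure less than their density. Matei and
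Meyer~\cite{MM} showed that cut-and-project sets whose window is an interval are
universal. We will describe all universal subsets of $\bZ$:
{\em $\{t^n\}_{n\in\Lambda}$ is a frame in $L^2(K)$ for every compact $K$ with $m(K)<D$
if and only if $\Lambda$ has lower uniform density at least $D$ in every arithmetic
progression} (Theorem~\ref{thm:sampling}). A criterion of this kind was known in
cyclic groups of prime power order~\cite{ACM,OSW}, where the proofs are algebraic.

Both results rest on one observation. A dimension count provides sequences that
live on the sites where $\xi$ takes an atomic value and have spectrum in the
{\em complement} of $\spt(\rho)$. The product of the conjugate of such a sequence
with a realization of $\xi$ has a spectral gap around the point $1$, whatever the
shape of $\spt(\rho)$. Szeg\H{o}'s prediction argument can be applied to this product,
provided that it is made to tolerate a small proportion of missing values.

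The last section concerns unimodular processes. It was shown in~\cite{BSW}, using a
theorem of Eremenko and Ostrovskii~\cite{EO}, that an ergodic unimodular process with
spectrum in an arc of measure less than $\frac12$ is a geometric progression, and
further restrictions were asked for. We will see that above $\frac12$ the set carrying
the spectral measure is unrestricted: {\em every measurable set of measure greater
than $\frac12$ carries the spectral measure of a mixing unimodular process}
(Theorem~\ref{thm:unimodular}). The proof is topological and is independent of the
other sections.

Two questions remain open here. We do not know whether the spectrum of every weakly
mixing unimodular process has measure at least $\frac12$. Nor do we know
whether~\eqref{eq:intro} holds for mixing fields on $\bZ^d$.

\section{Sequences with a prescribed spectrum}

Our processes are strictly stationary and square integrable, and
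$\bE[\xi(n)\bar\xi(k)]=\int t^{n-k}\dd\rho$. We do not subtract the mean, since this
affects only the mass of $\rho$ at the point $1$.

\subsection{The spectrum of a sequence}

A sequence $f\colon\bZ\to\bC$ of at most polynomial growth defines the distribution
\[
F_f(\phi)=\sum_{n\in\bZ}f(n)\widehat\phi(n),\qquad
\phi(t)=\sum_{n\in\bZ}\widehat\phi(n)t^n\in C^\infty(\bT)\,.
\]
Its support $\sigma(f)$ is the spectrum of $f$. Translating $f$ does not change the
spectrum. By the Borel--Cantelli lemma, almost every realization of $\xi$ grows at
most linearly. Since $\bE|F_\xi(\phi)|^2=\int|\phi|^2\dd\rho$, almost surely
$\sigma(\xi)\subseteq\spt(\rho)$; see~\cite[Theorem~1]{BSW}.

For a measurable set $E\subseteq\bT$, let $H(E)\subseteq\ell^2(\bZ)$ be the space of
sequences $g(n)=\int_Et^nh(t)\dd m(t)$ with $h\in L^2(E)$. The orthogonal projection
$Q_E$ onto $H(E)$ has the matrix $Q_E(n,k)=\int_Et^{n-k}\dd m$. If $E$ is compact,
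then $H(E)$ consists of all $\ell^2$-sequences with spectrum in $E$, and
\begin{equation}\label{eq:product}
\sigma(f\bar g)\subseteq\sigma(f)\cdot\bar E=\{t\bar s\colon t\in\sigma(f),\ s\in E\},
\qquad g\in H(E)\,.
\end{equation}
Indeed, $F_{f\bar g}(\phi)=\int_EF_f\bigl(\phi(\,\cdot\,\bar s)\bigr)\overline{h(s)}\dd m(s)$.

\subsection{Two lemmas on random supports}

For $B\subseteq\bZ$, let $M_B$ be the multiplication by $\one_B$, and let $\Pi_{B,E}$ be
the orthogonal projection onto $\ell^2(B)\cap H(E)$. Put
\[
w_E(B)=\Pi_{B,E}(0,0),\qquad\text{so that}\qquad\Pi_{B,E}(n,n)=w_E(B-n)\,.
\]
Clearly, $0\le w_E\le m(E)$, and $w_E(B)=0$ if $0\notin B$. The operators
$(M_BQ_EM_B)^j$ decrease strongly to $\Pi_{B,E}$, and their entries are continuous
functions of $B\in\{0,1\}^\bZ$. Hence the entries of $\Pi_{B,E}$ are Borel functions of
$B$, and $w_E$ is upper semicontinuous.

The first lemma is a standard count of dimensions in the sense of Murray and von
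Neumann. It is a stationary version of Landau's density condition.

\begin{lemma}\label{lem:dim}
If $B$ is a stationary random subset of $\bZ$, then
\[
\bE\,w_E(B)\ge\bP\{0\in B\}+m(E)-1\,.
\]
\end{lemma}

\noindent{\em Proof:} Consider the uniformly bounded measurable families of operators
$A_B$ on $\ell^2(\bZ)$ with $A_B(n+1,k+1)=A_{B-1}(n,k)$, and put $\tr A=\bE A_B(0,0)$.
By stationarity,
\[
\tr(AA')=\sum_n\bE[A(0,n)A'(n,0)]=\sum_n\bE[A(-n,0)A'(0,-n)]=\tr(A'A)\,.
\]
Take $A=(I-Q_E)M_B$. Then, for every $j$,
\[
\tr\bigl(I-(I-A^*A)^j\bigr)=\tr\bigl(I-(I-AA^*)^j\bigr)\le\tr(I-Q_E)=1-m(E)\,.
\]
As $j\to\infty$, the operator on the left tends strongly to the projection onto
$(\ker A)^\perp$, which is $M_B-\Pi_{B,E}$. \hfill$\Box$

\begin{lemma}\label{lem:gauss}
Let $B$ be a stationary random subset of $\bZ$. Let $(\gamma_k)$ be independent standard
Gaussian variables, independent of $B$, and put
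$\eta(n)=\sum_k\Pi_{B,E}(n,k)\gamma_k$. Then the pair $(B,\eta)$ is stationary, $\eta$
vanishes outside $B$, $\bE|\eta(0)|^2=\bE\,w_E(B)$, and the spectral measure of $\eta$ is
at most $\one_E\,m$.
\end{lemma}

\noindent{\em Proof:} We have $\bE[\eta(n)\bar\eta(k)]=\bE\,\Pi_{B,E}(n,k)$ and
$\Pi_{B,E}\le Q_E$. \hfill$\Box$

\section{An uncertainty principle}\label{sect:main}

Let $R_q$ be the event that $\xi(qn)=\xi(0)$ for all $n\in\bZ$, and let
$R=\bigcup_{q\ge1}R_q$. The event $R_q$ is invariant under the $q$-th power of the
shift, and the events $R_{j!}$ increase to $R$.

\begin{theorem}\label{thm:main}
Let $\xi\colon\bZ\to\bC$ be a stationary process with the spectral measure $\rho$. Then,
for every countable set $X\subset\bC$,
\[
\bP\bigl(\{\xi(0)\in X\}\setminus R\bigr)\le m(\spt(\rho))\,\bigl(1-\bP(R)\bigr)\,.
\]
\end{theorem}

\begin{corollary}\label{cor:atoms}
Every non-constant totally ergodic process satisfies~\eqref{eq:intro}. Conversely, if
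$K\subseteq\bT$ is compact and $0\le a<m(K)$, then there is a non-constant mixing
process with spectrum in $K$ and with $\bP\{\xi(0)=0\}\ge a$.
\end{corollary}

\begin{corollary}\label{cor:countable}
If a stationary process takes values in a countable set and $\spt(\rho)\ne\bT$, then
almost every realization is periodic.
\end{corollary}

The event $R$ cannot be left out. To see this, place a stationary Gaussian sequence
with a narrow spectrum on a random coset of $q\bZ$, and put zeroes elsewhere. The
closed support cannot be replaced by an arbitrary carrier of $\rho$ either, since a
two-valued coding of an irrational rotation has an atomic spectral measure.

\subsection{Prediction with erasures}

We need a version of the $\delta$-prediction lemma of~\cite{BSW} in which some of the
values are unknown. They are removed by a multiplier, as in the classical proofs of
Fabry's gap theorem.

\begin{lemma}\label{lem:predict}
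Given a closed arc $J\subsetneqq\bT$, there are $\e,c>0$ and $C>1$ with the following
property. Let $\sigma(f)\subseteq J$ and $|f(n)|\le M(1+|n|)$. Let $L\in\bN$, and let
$Z\subset\{1,\ldots,L\}$ satisfy $|Z|\le\e L$. Then
\[
|f(0)|\le CMe^{-cL}+C^L\max\bigl\{|f(n)|\colon1\le n\le L,\ n\notin Z\bigr\}\,,
\]
and the same holds with $f(-n)$ in place of $f(n)$. In particular, if the set
$\{n\ge1\colon f(n)\ne0\}$ has upper density less than $\e$, then $f=0$.
\end{lemma}

\noindent{\em Proof:} Take a closed arc $J'\ne\bT$ that contains $J$ in its interior, and put
$J_s=\{te^u\colon t\in J',\ u\in\bC,\ |u|\le s\}$. Fix $r\in(0,1)$ so small that $J_{2r}$
lies in a closed annular sector with connected complement. By Runge's theorem, applied
to $1/z$, there is a polynomial $U$ with $U(0)=1$ and $|U|\le\frac12$ on $J_{2r}$. Let
$d=\deg U$, $P_0=U^{\lfloor L/d\rfloor}$, and
\[
P=\prod_{k\in Z}\Bigl(1-\frac1k\,z\frac{{\rm d}}{{\rm d}z}\Bigr)P_0=\sum_{n=0}^Lp_nz^n,
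\qquad p_n=\widehat{P_0}(n)\prod_{k\in Z}\Bigl(1-\frac nk\Bigr)\,.
\]
Then $p_0=1$ and $p_n=0$ for $n\in Z$. The last product is at most $\binom{2L}L$ in
modulus, so $\sum|p_n|\le C^L$.

By Cauchy's inequalities,
$|(z\frac{{\rm d}}{{\rm d}z})^jP_0|\le j!\,r^{-j}2^{-\lfloor L/d\rfloor}$ on $J_r$. A product of
$j$ distinct positive integers is at least $j!$. Hence, on $J_r$,
\[
|P|\le\sum_j\binom{|Z|}jr^{-j}\,2^{-\lfloor L/d\rfloor}
=(1+1/r)^{|Z|}\,2^{-\lfloor L/d\rfloor}\le2\cdot2^{-L/(2d)}\,,
\]
provided that $\e\log(1+1/r)\le\frac{\log2}{2d}$. Using Cauchy's inequalities once more, we get
$\|P\|_{C^3(J')}\lesssim e^{-cL}$. Take $\chi\in C^\infty(\bT)$ supported in $J'$ and equal to
$1$ near $J$. Then
\[
\Bigl|f(0)+\sum_{1\le n\le L,\ n\notin Z}p_nf(n)\Bigr|=|F_f(P)|=|F_f(\chi P)|
\lesssim M\|\chi P\|_{C^3(\bT)}\lesssim Me^{-cL}\,.
\]
This proves the inequality. For $f(-n)$ we use the arc $\bar J$. For the last assertion,
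apply the inequality to each translate of $f$ and let $L\to\infty$. \hfill$\Box$

\subsection{Proof of Theorem~\ref{thm:main}}

We realize the process on $\Omega=\bC^\bZ$ with the shift $T$, so that a point $\omega$ is a
realization. Put $K=\spt(\rho)$. We will only use that, almost surely, $\omega$ grows at
most linearly and $\sigma(\omega)\subseteq K$. This property passes to almost every
ergodic component, and the inequality to be proved is linear in $\bP$. Thus we may assume
that $\bP$ is ergodic. We may also assume that $\emptyset\ne K\ne\bT$.

Fix a non-empty {\em finite} set $X\subset\bC$ and a non-empty compact set
$E\subset\bT\setminus K$. Put
\[
B_\omega=\{n\colon\omega(n)\in X\},\qquad\Pi_\omega=\Pi_{B_\omega,E},\qquad
w(\omega)=\Pi_\omega(0,0)\,.
\]
The heart of the proof is the claim that, up to a null set,
\begin{equation}\label{eq:claim}
\{w>0\}\subseteq R\,.
\end{equation}

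The compact set $K\cdot\bar E$ does not contain $1$, so it lies in a closed arc $J\ne\bT$.
Let $\e,c,C$ be the constants of Lemma~\ref{lem:predict} for this arc. For two
realizations $\omega,\omega'$ and $k\in\bZ$, put
\begin{align*}
\Delta(\omega,\omega')&=\{n\colon w(T^n\omega)>0,\ \omega(n)\ne\omega'(n)\}\,,\\
f_k(n)&=\bigl(\omega(n)-\omega'(n)\bigr)\,\overline{\Pi_\omega(n,k)}\,.
\end{align*}
The column $\Pi_\omega(\,\cdot\,,k)$ belongs to $H(E)$, so $\sigma(f_k)\subseteq J$
by~\eqref{eq:product}. Since $|\Pi_\omega(n,k)|^2\le w(T^n\omega)w(T^k\omega)$, the sequence
$f_k$ vanishes outside $\Delta$. Moreover,
\[
f_k(k)=\bigl(\omega(k)-\omega'(k)\bigr)\,w(T^k\omega)
\]
is non-zero for $k\in\Delta$. The last assertion of Lemma~\ref{lem:predict} now gives a
dichotomy:
\begin{equation}\label{eq:dich}
\text{either $\Delta=\emptyset$, or $\Delta\cap\bN$ has upper density at least $\e$.}
\end{equation}

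\subsubsection{Close realizations do not disagree}

We show that there is a set $\Omega_1$ of positive probability such that
$\Delta(\omega,\omega')=\emptyset$ for all $\omega,\omega'\in\Omega_1$.

Choose $\tau>0$, smaller than all distances between points of $X$, such that the event
\[
N=\{0<w(\omega)<\tau\}\cup\{0<{\rm dist}(\omega(0),X)<\tau\}
\]
has probability less than $\e/6$. By the ergodic theorem, there are $M$, $L_0$ and a set
$\Omega_0$ of positive probability on which $\sigma(\omega)\subseteq K$,
$|\omega(n)|\le M(1+|n|)$, and
\[
\#\{n\colon|n|\le L,\ T^n\omega\in N\}\le\e L/3\qquad\text{for all }L\ge L_0\,.
\]
Choose $L_1\ge L_0$ so that $2CM(1+L)e^{-cL}<\tau^2$ for all $L>L_1$. The space
$\bC^{2L_1+1}$ is a countable union of cubes of diameter less than $\tau$. Hence there is
$\Omega_1\subseteq\Omega_0$ of positive probability such that
$|\omega(n)-\omega'(n)|<\tau$ whenever $\omega,\omega'\in\Omega_1$ and $|n|\le L_1$.

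Fix $\omega,\omega'\in\Omega_1$. Call a point $k\in\Delta$ {\em visible} if
$w(T^k\omega)\ge\tau$ and $|\omega(k)-\omega'(k)|\ge\tau$. Suppose that $n\in\Delta$ is not
visible. Then either $0<w(T^n\omega)<\tau$, or $0<|\omega(n)-\omega'(n)|<\tau$. In the
second case $0<{\rm dist}(\omega'(n),X)<\tau$, because $\omega(n)\in X$. So one of
$T^n\omega$, $T^n\omega'$ lies in $N$. Therefore, for $L\ge L_0$, at most $2\e L/3$ points of
$\Delta\cap[-L,L]$ are not visible.

Suppose that visible points exist. Let $k$ be one nearest to the origin, and let $L=|k|$.
Then $L>L_1$. The $L$ sites next to $k$ on the side of the origin lie in $(-L,L)$, so $f_k$
is non-zero at no more than $\e L$ of them. Also
$|f_k(k+n)|\le2M(1+L)(1+|n|)$. Lemma~\ref{lem:predict}, applied to $f_k(k+\cdot)$, gives
\[
\tau^2\le|f_k(k)|\le2CM(1+L)e^{-cL}<\tau^2\,,
\]
a contradiction. Thus no point is visible, and $\Delta\cap\bN$ has upper density at most
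$2\e/3$. By~\eqref{eq:dich}, $\Delta=\emptyset$.

\subsubsection{Passing to the Kronecker factor}

Let $\kappa\colon\Omega\to G$ be the Kronecker factor. Here $G$ is a compact abelian group and
$\kappa(T\omega)=\kappa(\omega)+\alpha$. For a bounded function $a$ on $\Omega$, let
$\widetilde a$ be its conditional expectation, viewed as a function on $G$. We use the
classical fact (see~\cite[Chapter~4]{Fur}) that, for bounded $a,b$ and
$\bP\times\bP$-almost every pair,
\[
\lim_{L\to\infty}\frac1L\sum_{n=1}^La(T^n\omega)b(T^n\omega')
=\int_G\widetilde a(y)\,\widetilde b\bigl(y+\kappa(\omega')-\kappa(\omega)\bigr)\dd y\,.
\]
The indicator of the event $\{0\in\Delta\}$ equals $\sum_{x\in X}a_x(\omega)b_x(\omega')$, where
$a_x=\one_{\{w>0,\ \omega(0)=x\}}$ and $b_x=\one_{\{\omega(0)\ne x\}}$. Hence, for almost every
pair, the density of $\Delta\cap\bN$ equals $h(\kappa(\omega')-\kappa(\omega))$, where
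\[
h(z)=\sum_{x\in X}\int_G\widetilde a_x(y)\,\widetilde b_x(y+z)\dd y
\]
is a {\em continuous} function on $G$. By~\eqref{eq:dich}, $h$ takes no values in $(0,\e)$.

The map $(\omega,\omega')\mapsto\kappa(\omega')-\kappa(\omega)$ takes the restriction of
$\bP\times\bP$ to $\Omega_1\times\Omega_1$ to the measure with the density
$\int_G\widetilde\one_{\Omega_1}(y)\widetilde\one_{\Omega_1}(y+z)\dd y$. This density is
continuous and is positive at $z=0$. By the previous step, $h$ vanishes almost everywhere
with respect to it. Therefore $h(0)=0$.

Thus $\{h=0\}$ is a compact open neighbourhood of $0$. Its stabilizer under translations
is an open subgroup $G_0$, on which $h$ vanishes. Let $q$ be the index of $G_0$. Since
$q\alpha\in G_0$, the preimages $\Omega^1,\ldots,\Omega^q$ of the cosets of $G_0$ are
$T^q$-invariant. For almost every pair in $\Omega^i\times\Omega^i$, the set
$\Delta\cap\bN$ has zero density, so $\Delta$ is empty by~\eqref{eq:dich}. For such a pair,
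$w(\omega)>0$ implies $\omega'(0)=\omega(0)$. Hence, if $\Omega^i$ meets $\{w>0\}$ in positive
measure, then the function $\omega'\mapsto\omega'(0)$ is almost surely constant on $\Omega^i$.
By invariance, $\Omega^i\subseteq R_q$ up to a null set. This proves~\eqref{eq:claim}.

\subsubsection{Completing the proof}

By Lemma~\ref{lem:dim}, by~\eqref{eq:claim}, and since $w\le m(E)$,
\[
\bP\{\xi(0)\in X\}+m(E)-1\le\bE\,w\le m(E)\,\bP(R)\,.
\]
Let $X_*$ be the set of all atoms of $\xi(0)$. Letting $X\uparrow X_*$ and
$m(E)\uparrow1-m(K)$, we obtain
\[
\bP\{\xi(0)\in X_*\}-\bP(R)\le m(K)\bigl(1-\bP(R)\bigr)\,.
\]
(If $X_*$ is empty, there is nothing to prove.) The function $\xi(0)\one_{R_q}$ is
$T^q$-invariant, and $T^q$ has finitely many ergodic components, so this function takes
finitely many values. Hence $R\subseteq\{\xi(0)\in X_*\}$ up to a null set, and the left-hand
side above equals $\bP(\{\xi(0)\in X_*\}\setminus R)$. A countable set disjoint from $X_*$ has
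probability zero, so the theorem follows. \hfill$\Box$

\subsection{Proofs of the corollaries}

Let $\xi$ be totally ergodic. If $\bP(R_q)>0$, then $\bP(R_q)=1$, so $\xi(0)$ is
$T^q$-invariant and hence constant. Thus $\bP(R)=0$ for a non-constant process,
and~\eqref{eq:intro} follows. For the converse, let $B$ contain each integer
independently with probability $1-a$, and take the process $\eta$ of
Lemma~\ref{lem:gauss} with $E=K$. It is a factor of an i.i.d.\ sequence, so it is mixing.
It has zero mean, and its variance is at least $m(K)-a>0$ by Lemma~\ref{lem:dim}. This
proves Corollary~\ref{cor:atoms}.

In Corollary~\ref{cor:countable} we may assume that the process is ergodic.
Theorem~\ref{thm:main} gives $\bP(R)=1$. Take $\e$ from Lemma~\ref{lem:predict} for an arc
containing $\spt(\rho)$, and take $q$ with $\bP(R_q)>1-\e$. Almost surely, the sequence
$\xi(n+q)-\xi(n)$ is non-zero only on a set of density less than $\e$. By
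Lemma~\ref{lem:predict}, it vanishes. \hfill$\Box$

\section{Universal sampling sets}\label{sect:sampling}

A set $\Lambda\subseteq\bZ$ is a {\em sampling set} for $H(K)$ if
\[
\sum_{n\in\bZ}|f(n)|^2\le C\sum_{n\in\Lambda}|f(n)|^2,\qquad f\in H(K)\,.
\]
Equivalently, $\{t^n\}_{n\in\Lambda}$ is a frame in $L^2(K)$. The {\em lower uniform density} of
$\Lambda$ in the progression $q\bZ+j$ is
\[
D^-(\Lambda;q,j)=\lim_{L\to\infty}\ \inf_{k\in\bZ}\ \frac1L\,
\#\{n\colon k<n\le k+L,\ qn+j\in\Lambda\}\,.
\]

\begin{theorem}\label{thm:sampling}
Let $\Lambda\subseteq\bZ$ and $0<D\le1$. The following conditions are equivalent:

\smallskip\noindent{\rm (A)} $D^-(\Lambda;q,j)\ge D$ for all $q\in\bN$ and $j\in\bZ$;

\smallskip\noindent{\rm (B)} $\Lambda$ is a sampling set for $H(K)$ for every compact
$K\subset\bT$ with $m(K)<D$.
\end{theorem}

For instance, let $P$ be a real polynomial with an irrational coefficient other than the
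constant term, and let $W\subseteq\bR/\bZ$ be open and non-empty. By Weyl's theorem, in its
form that is uniform in translations, the set $\{n\colon P(n)\in W\}$ satisfies~(A) with
$D=|W|$. The case in which $P$ is linear and $W$ is an interval is the one considered by Matei
and Meyer. By Gelfond's estimate~\cite{Gel}, the Thue--Morse set of integers $n$ such that
$|n|$ has an even sum of binary digits satisfies~(A) with $D=\frac12$.

\subsection{Random sets of uniqueness}

\begin{lemma}\label{lem:unique}
Let $\Lambda$ be a stationary random subset of $\bZ$ that, almost surely, has relative density
at least $D$ in $q\bZ$ for every $q$. Let $K$ be compact with $m(K)<D$. Then
$\bE\,w_K(\bZ\setminus\Lambda)=0$. In other words, almost surely no non-zero element of $H(K)$
vanishes on $\Lambda$.
\end{lemma}

\noindent{\em Proof:} Let $\eta$ be the process of Lemma~\ref{lem:gauss} for
$B=\bZ\setminus\Lambda$ and $E=K$, and define $R_q$ and $R$ for $\eta$. The complement $R_q^c$ is
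invariant under the $q$-th power of the shift of the pair $(\Lambda,\eta)$. By the ergodic
theorem for this power, $\bP(\{0\in\Lambda\}\cap R_q^c)\ge D\,\bP(R_q^c)$. Letting
$q=j!\to\infty$ and applying Theorem~\ref{thm:main} with $X=\{0\}$, we get
\[
D\,\bP(R^c)\le\bP\bigl(\{\eta(0)=0\}\setminus R\bigr)\le m(K)\,\bP(R^c)\,.
\]
Hence $\bP(R)=1$. On $R_q$, the sequence $\eta$ is constant on $q\bZ$, and $q\bZ$ meets
$\Lambda$, where $\eta$ vanishes. Therefore $\bE\,w_K(B)=\bE|\eta(0)|^2=0$. \hfill$\Box$

\subsection{From a single sequence to a stationary set}

The translates of a non-zero sequence may tend to zero, so we cannot simply pass to a
stationary limit of the sequence itself. We pass to the limit in its support instead.

\begin{lemma}\label{lem:limit}
Let $K_1,K_2\subsetneqq\bT$ be compact, with $K_1$ in the interior of $K_2$. Let $f\ne0$ be a
bounded sequence with $\sigma(f)\subseteq K_1$ that vanishes outside a set $B_0$. Then there is
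a stationary random set $B$, with values in the closure of the translates of $B_0$ in
$\{0,1\}^\bZ$, such that $\bE\,w_{K_2}(B)>0$.
\end{lemma}

\noindent{\em Proof:} We may assume that $|f|\le1$ and $f(0)\ne0$. Take $\e$ and $C$ from
Lemma~\ref{lem:predict} for an arc containing $K_1$. By that lemma, for all large $L$ the set
\[
\{n\colon1\le n\le L,\ |f(n)|\ge(2C)^{-L}\}
\]
has more than $\e L$ elements. Fix an integer $r\ge4$ such that $K_1\cdot I\subseteq K_2$, where
$I=\{e^{2\pi{\rm i}\theta}\colon|\theta|\le1/r\}$. Choose a subset $S$ of the above set that lies
in one residue class modulo $r$ and has $|S|\ge\e L/r$.

Put $s(x)=\sin(\pi x)/(\pi x)$. Let $V$ be the space of sequences
\[
v(n)=f(n)\,s\Bigl(\frac n{rL}\Bigr)^{L}\,\sum_{k\in S}a_k\,s\Bigl(\frac{n-k}r\Bigr),
\qquad a\in\bC^S\,.
\]
Each of the two factors after $f(n)$ has spectrum in the arc $|\theta|\le1/(2r)$.
By~\eqref{eq:product}, $V\subseteq\ell^2(B_0)\cap H(K_2)$.

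For $k\in S$ we have $v(k)=f(k)\,s(k/(rL))^L\,a_k$ and $s(k/(rL))\ge\frac12$. Therefore
$\|v\|_2\ge(4C)^{-L}\|a\|_2$, and $\dim V=|S|$. The sequences $s((\,\cdot-k)/r)$, $k\in S$, are
orthogonal and have norm $\sqrt r$. So, for a fixed integer $A\ge2C$,
\[
\Bigl(\sum_{|n|>ArL}|v(n)|^2\Bigr)^{1/2}\le(\pi A)^{-L}\sqrt r\,\|a\|_2
\le\sqrt r\,(2/\pi)^L\,\|v\|_2\,.
\]
Thus, for large $L$, at least half of $\|v\|_2^2$ comes from $|n|\le ArL$. If $(v_i)$ is an
orthonormal basis of $V$, then $\Pi_{B_0,K_2}(n,n)\ge\sum_i|v_i(n)|^2$. Hence
\[
\frac1{2ArL+1}\sum_{|n|\le ArL}w_{K_2}(B_0-n)\ge\frac{|S|}{2(2ArL+1)}\ge\frac\e{6Ar^2}\,.
\]
Let the law of $B$ be a weak limit point of the uniform distributions on the translates
$B_0-n$, $|n|\le ArL$. It is stationary. Since $w_{K_2}$ is upper semicontinuous,
$\bE\,w_{K_2}(B)\ge\e/(6Ar^2)$. \hfill$\Box$

\subsection{Proof of Theorem~\ref{thm:sampling}}

\subsubsection{(A) implies (B)}

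Choose compact sets $K_1,K_2$ with $K\subset{\rm int}\,K_1$, $K_1\subset{\rm int}\,K_2$ and
$m(K_2)<D$. Condition~(A) is inherited by every set in the closure $\mathcal O$ of the
translates of $\Lambda$ in $\{0,1\}^\bZ$. The rest of the argument follows Beurling's method of
weak limits, as presented in~\cite{OUbook}.

First we claim that, for some constant $C$,
\begin{equation}\label{eq:sup}
\sup_\bZ|f|\le C\sup_\Lambda|f|\qquad\text{for all bounded $f$ with }\sigma(f)\subseteq K_1\,.
\end{equation}
If not, there are such sequences $f_j$ and integers $n_j$ with $|f_j|\le1$,
$|f_j(n_j)|\ge\frac12$ and $\sup_\Lambda|f_j|\to0$. Along a subsequence, $f_j(\,\cdot+n_j)\to f$
pointwise and $\Lambda-n_j\to\Lambda'\in\mathcal O$. The limit $f$ is bounded and non-zero, has
spectrum in $K_1$, and vanishes on $\Lambda'$. Lemma~\ref{lem:limit}, with
$B_0=\bZ\setminus\Lambda'$, gives a stationary random set $B$ whose complement lies in
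$\mathcal O$ and for which $\bE\,w_{K_2}(B)>0$. This contradicts Lemma~\ref{lem:unique}.

Now take a small symmetric closed arc $I$ around $1$ with $K\cdot I\subseteq K_1$, and a real
sequence $\psi\in H(I)$ with $\psi(0)=1$. For $f\in H(K)$, apply~\eqref{eq:sup} to
$f\cdot\psi(\,\cdot-k)$. We get
\[
|f(k)|^2\le C^2\sum_{n\in\Lambda}|f(n)|^2\,\psi(n-k)^2\,.
\]
Summation over $k$ proves~(B). \hfill$\Box$

\subsubsection{(B) implies (A)}

Let $I$ be a closed arc with $m(I)<D$, and put $K=\{t\colon t^q\in I\}$, so that $m(K)=m(I)$.
Given $g\in H(I)$, put $f(qn+j)=g(n)$, and let $f$ vanish outside $q\bZ+j$. Then $f\in H(K)$.
Therefore $\{n\colon qn+j\in\Lambda\}$ is a sampling set for $H(I)$. By Landau's
theorem~\cite{Landau}, a sampling set has lower uniform density at least the measure of the
spectrum, so $D^-(\Lambda;q,j)\ge m(I)$. It remains to let $m(I)\uparrow D$. \hfill$\Box$

\section{Unimodular processes}\label{sect:unimodular}

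\begin{theorem}\label{thm:unimodular}
Let $E\subseteq\bT$ be a measurable set with $m(E)>\frac12$. Then there is a mixing stationary
process $\xi\colon\bZ\to\bT$ whose spectral measure has a bounded density that vanishes
almost everywhere outside $E$.
\end{theorem}

By the result of~\cite{BSW} quoted in the introduction, $\frac12$ cannot be replaced by a
smaller number.

We will find periodic sequences of large prime period by a Borsuk--Ulam argument, and then
pass to the limit. The $\bZ_p$-topology of spaces of periodic points was used for other
purposes in~\cite{TTY}. Our main point is that bounds on spectral densities, and hence mixing,
can be enforced by a small number of equivariant equations.

\subsection{A topological lemma}

Let $p$ be an odd prime and $\zeta=e^{2\pi{\rm i}/p}$. For $1\le k\le p-1$, let
$l_k\in\{1,\ldots,p-1\}$ be the inverse of $k$ modulo $p$. Let $Y$ be the set of $p$-periodic
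sequences $x\colon\bZ\to\bT$ whose mean value $\langle x\rangle$ is real and positive. We
identify $Y$ with an open subset of the torus $\bT^p/\bT$, so it is an oriented manifold of
dimension $p-1$. The shift $T$ preserves the orientation. It fixes the sequence $x\equiv1$ and
generates a free action of $\bZ_p$ on the rest of $Y$.

The next lemma is a form of the principle of Conner and Floyd~\cite{CF} that an action of
$\bZ_p$ on a closed oriented manifold cannot have exactly one fixed point.

\begin{lemma}\label{lem:BU}
Let $2r<p-1$, and let $\Psi\colon Y\to\bC^r$ be continuous with $\Psi(Tx)=\zeta\Psi(x)$. Then,
for every $a\in(0,1)$, the map $\Psi$ has a zero with $\langle x\rangle=a$.
\end{lemma}

\noindent{\em Proof:} Suppose not. The invariant open set $O=\{\langle x\rangle>a\}$ is
relatively compact in $Y$, and $\Psi\ne0$ on $\partial O$. Adding zero coordinates, we view
$\Psi$ as a map to $\bC^{(p-1)/2}$. Its image lies in a proper subspace, so
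$\deg(\Psi,O,0)=0$.

Near the fixed point, the Fourier coefficients $z_1,\ldots,z_{(p-1)/2}$ of the real sequence
$\arg x(n)$ are local coordinates, and $z_k(Tx)=\zeta^kz_k(x)$. The map
$\Psi_0=(z_k^{l_k})_k$ satisfies $\Psi_0(Tx)=\zeta\Psi_0(x)$. It has an isolated zero of index
$\pm\prod_kl_k$ at the fixed point. Using an invariant cut-off function, we make $\Psi$ equal
to $\Psi_0$ on a small invariant ball, without changing it on $\partial O$.

Outside this ball the action is free, so equivariant maps are sections of a vector bundle
over the quotient. Hence there we can approximate $\Psi$ by a smooth equivariant map
transversal to $0$. Its zeroes form orbits of $p$ points, and the points of one orbit have the
same sign. Therefore $\deg(\Psi,O,0)\equiv\pm\prod_kl_k\not\equiv0\pmod p$, a contradiction.
\hfill$\Box$

\subsection{Proof of Theorem~\ref{thm:unimodular}}

Fix $\delta>0$ with $2\delta<m(E)-\frac12$. Let $\Phi_0,\Phi_1,\ldots$ be continuous functions on
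$\bT^\bZ$ with $|\Phi_j|\le1$, whose linear span is dense in $C(\bT^\bZ)$, and with
$\Phi_0(x)=x(0)$. Approximating $E$ in measure by finite unions of arcs, choose sets
$S_p\subseteq\{1,\ldots,p-1\}$ such that the measures $\frac1p\sum_{k\in S_p}\delta_{\zeta^k}$
converge weakly to $\one_E\,m$ as $p\to\infty$.

For $x\in Y$, put
\[
c_{j,k}(x)=\frac1p\sum_{n=0}^{p-1}\Phi_j(T^nx)\,\zeta^{-kn}\,.
\]
Then $c_{j,k}(Tx)=\zeta^kc_{j,k}(x)$ and $\sum_{k=0}^{p-1}|c_{j,k}|^2\le1$. For $b\ge0$ and
$1\le k\le p-1$, define the continuous function
\[
y_{j,k}^{\,b}=\max(|c_{j,k}|-b,\,0)\,\Bigl(\frac{c_{j,k}}{|c_{j,k}|}\Bigr)^{l_k},
\]
which is set to zero where $c_{j,k}=0$. It satisfies $y_{j,k}^{\,b}(Tx)=\zeta\,y_{j,k}^{\,b}(x)$.

Let $r_j=\lfloor2^{-j}\delta p\rfloor$. For those $j$ with $r_j\ge1$, let $b_j=r_j^{-1/2}$.
Consider the equations
\begin{align}
y_{0,k}^{\,0}&=0, && 1\le k\le p-1,\ \ k\notin S_p\,,\label{eq:support}\\
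\sum_{k=1}^{p-1}k^i\,y_{j,k}^{\,b_j}&=0, && 0\le i<r_j,\ \ j\ge0\,.\label{eq:flat}
\end{align}
There are at most $(1-m(E)+2\delta+o(1))p$ of them, which is less than $(p-1)/2$ for large $p$.
By Lemma~\ref{lem:BU}, they have a solution $x_p\in Y$ with $\langle x_p\rangle=1/p$.

For a fixed $j$, fewer than $r_j$ of the numbers $|c_{j,k}|$ exceed $b_j$. So fewer than $r_j$
terms of the sums~\eqref{eq:flat} are non-zero. By Vandermonde's determinant, all the terms
vanish. Thus
\begin{equation}\label{eq:bound}
|c_{j,k}(x_p)|^2\le1/r_j,\qquad1\le k\le p-1\,.
\end{equation}

Let $\mu_p$ be the uniform measure on the orbit of $x_p$. Let $\mu$ be a weak limit point of the
measures $\mu_p$, and let $\xi$ be the unimodular stationary process with the law $\mu$. With
respect to $\mu_p$, the spectral measure of $\Phi_j-\int\Phi_j\dd\mu_p$ is
$\sum_{k\ne0}|c_{j,k}(x_p)|^2\delta_{\zeta^k}$. Covariances of continuous functions converge along
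with the measures. Hence, by~\eqref{eq:bound}, the spectral measure of
$\Phi_j-\int\Phi_j\dd\mu$ with respect to $\mu$ is at most $2^j\delta^{-1}m$.

The functions with an absolutely continuous spectral measure form a closed subspace of
$L^2(\mu)$. We have just seen that this subspace contains all functions of zero mean. By the
Riemann--Lebesgue lemma, $\mu$ is mixing. Finally, $\bE\,\xi(0)=\lim\langle x_p\rangle=0$,
and~\eqref{eq:support} together with~\eqref{eq:bound} shows that the spectral measure of $\xi$ is
at most $\delta^{-1}\one_E\,m$. \hfill$\Box$

\end{document}
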